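# Higher-order MDS Reed–Solomon codes in deterministic polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed $\ell$ we construct MDS($\ell$) Reed–Solomon codes in deterministic polynomial time, at every rate and in every fixed positive characteristic. These codes meet the generalized Singleton bound exactly for all list sizes below $\ell$, and they yield maximally recoverable tensor codes. At constant rate, the best previous constructions took quasipolynomial time for $\ell=3$ and exponential time for $\ell\ge4$, even for general linear codes. Following Kumar and Volk's construction of hard matrices, we replace indeterminates by powers of one algebraic element, with exponents from a Sidon set of small order. The main work is to prove that constant order suffices.

## 1. Introduction

Let $G$ be a generator matrix of an $[n,k]$ code, and let $G_A$ be the span of its columns indexed by $A\subseteq[n]$. The code is **MDS($\ell$)** [BGM22] if, for all sets $A_1,\dots,A_\ell$ of size at most $k$, the space $G_{A_1}\cap\dots\cap G_{A_\ell}$ has the same dimension as it does for a matrix of independent indeterminates.

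For distinct points $\alpha_1,\dots,\alpha_n$, write
$$\mathrm{RS}_k(\alpha)=\{(f(\alpha_1),\dots,f(\alpha_n)):\deg f<k\}.$$
Throughout, $z=(z_1,\dots,z_n)$ is a tuple of independent indeterminates.

An $[n,k]$ code *meets the generalized Singleton bound for list size $L$*, in the average-radius sense, if every word $y$ and all distinct codewords $c_0,\dots,c_L$ satisfy
$$\sum_{j=0}^L \operatorname{dist}(c_j,y)>L(n-k).$$
In particular, every Hamming ball of radius $\frac{L}{L+1}(n-k)$ then contains at most $L$ codewords.

We use three results of Brakensiek, Gopi and Makam.

* **(F1)** $\mathrm{RS}_k(z)$ is MDS($\ell$) for every $\ell$ [BGM23]. This rests on the GM-MDS theorem [Lov, YH].
* **(F2)** A code is MDS($\ell$) if and only if its dual meets the generalized Singleton bound for all list sizes $L\le\ell-1$ [BGM23].
* **(F3)** A code is MDS($\ell$) if and only if its tensor product with the $[\ell,\ell-1]$ parity code is maximally recoverable [BGM22]. This means that it corrects every erasure pattern that a generic tensor code with the same parameters corrects.

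### Previous work

By (F1), random evaluation points in a large enough field work. Finding such codes deterministically and efficiently has been an open problem [BDG, CGG+]. For general $k$, the known constructions are as follows.

| Source | Order | Bits per field element |
|---|---|---|
| Shangguan–Tamo [ST] | $\ell=3,4$ | $k^n$ and $(3k)^n$ |
| Roth [Roth] | $\ell=3$ | $k^{O(k)}\log n$ |
| Brakensiek–Dhar–Gopi [BDG] | all $\ell$ | $(\ell k)^{O(\ell k)}\log n$ |
| Chatterjee–Ghosh–Guo–Gurjar–Raj–Zhang [CGG+] | $\ell=3$ | quasipolynomial in $n$ |
| **This paper** | **every fixed $\ell$** | **polynomial in $n$** |

Every MDS(3) code needs a field of size at least $\binom{n-2}{k-1}-1$ [BDG]. So at constant rate, $\Omega(n)$ bits per element are necessary. For $k=3$, fields of size $O(n^3)$ suffice [BDG, FNS].

Two recent advances concern decoding at a fixed relative gap $\eta>0$ from capacity. Over large enough prime fields, every evaluation set gives polynomial list size [BCP+]. Alrabiah, Goyal and Guruswami [AGG] construct Reed–Solomon codes with list size $O(1/\eta)$ over fields of size $n^{O_\eta(1)}$. These fixed-gap guarantees do not imply the exact bound or the MDS($\ell$) property.

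### Results

**Theorem 1.** There is a deterministic algorithm that, given $n,\ell\ge2$ and a prime $p$, runs in time $p^{O(1)}n^{2^{O(\ell)}}$ and outputs an extension of $\mathbb F_p$ of degree $n^{2^{O(\ell)}}$, together with distinct elements $\alpha_1,\dots,\alpha_n$ of it. For every $1\le k<n$:

1. $\mathrm{RS}_k(\alpha)$ is MDS($\ell$).
2. It meets the generalized Singleton bound for every list size $L\le\ell-1$.
3. Its tensor product with the $[\ell,\ell-1]$ parity code is maximally recoverable.

The points have a closed form. Given a field $\mathbb F$ and an integer $t\ge1$, put
$$D=tn^2,\qquad B=Dn^{2t}+1,\qquad e_m=\sum_{s=0}^{2t}m^sB^{s+1}\quad(m\in[n]).$$
Let $\theta$, in an extension of $\mathbb F$, be a root of no nonzero polynomial over $\mathbb F$ of degree at most $De_n=n^{O(t^2)}$. Set
$$\alpha_i=\theta^{\,i}+\sum_{m=i}^n\theta^{\,e_m}.\tag{1}$$
These points are distinct, because each difference is a nonzero polynomial in $\theta$ of degree at most $e_n$.

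Theorem 1 follows from a more general statement. A **system of width $d$** is a list $V_1,\dots,V_n$ of matrices with $d$ columns. The **type** of an index $i$ is the subspace $U_i=\ker V_i$. For points $\beta_i$ in an extension $K'$ of the field of the system, define
$$\mathrm{Sol}_k(\beta)=\{f\in K'[x]^d:\ \deg f<k,\ \ V_if(\beta_i)=0\text{ for all }i\}.$$
This is the kernel of the matrix $R_k(\beta)$ with row blocks $V_i\otimes(1,\beta_i,\dots,\beta_i^{k-1})$.

**Theorem 2.** Let $t\ge 4Md\,8^d$, and let $\alpha$ be given by (1). For every system over $\mathbb F$ of width $d$ with at most $M$ distinct types, and every $1\le k\le n$,
$$\dim\mathrm{Sol}_k(\alpha)=\dim\mathrm{Sol}_k(z).$$

Our exponent is large. We do not reach the field size $O_{\ell,k}(n^{(\ell-1)k})$ asked for in [BDG], and we give no decoding algorithm.

### Method

Kumar and Volk [KV], building on Shoup and Smolensky, observed that their lower bounds need only the $t$-wise products of matrix entries to behave generically, for a small $t$. They obtain this by using entries $y^{e}$ with exponents from a $t$-wise Sidon set, and then replacing $y$ by an algebraic element of high degree. We use the same two steps.

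Our determinants have degree up to $dk(k-1)$ in $n$ variables, so no small $t$ is apparent. We show that, after a shift, each relevant determinant has a monomial involving only a constant number of the *consecutive differences* of its variables. There are two stages.

* Translating at most $d-1$ prefixes of any tuple of distinct points makes it generic up to a constant defect (Section 3).
* Moving a constant number of single points removes that defect (Section 4).

Here is the simplest case of the first stage. Let $d=2$ and $n=2k$, and let each $V_i$ have rank one. Suppose there is a solution $(P,Q)$ with coprime entries and degree $\delta$, where $1\le\delta<k$. Translate the first $k-\delta$ points by one indeterminate. For any solution $(P',Q')$ of the new system, $PQ'-QP'$ has degree less than $k+\delta$ and vanishes at the $k+\delta$ unmoved points. Hence $(P',Q')=A\cdot(P,Q)$ with $\deg A<k-\delta$. Since $P/Q$ is nonconstant, $A$ must vanish at every moved point. Thus $A=0$.

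Shifting to create a monomial of small support is a familiar strategy in identity testing [ASS]. Our induction through a critical subobject is modelled on proofs of Hall's theorem and of the GM-MDS theorem. Lemma 3 is in the spirit of the Grauert–Mülich theorem.

## 2. Vector bundles on the line

Let $K$ be any field, and let $x$ be the affine coordinate on $\mathbb P^1_K$. By the Birkhoff–Grothendieck theorem (see [HM]), every vector bundle $\mathcal E$ of rank $d$ is isomorphic to
$$\mathcal O(b_1)\oplus\dots\oplus\mathcal O(b_d),\qquad b_1\ge\dots\ge b_d.$$
The $b_j$ are unique, are unchanged by field extension, and sum to $\deg\mathcal E$. Write $\operatorname{top}\mathcal E=b_1$. We say that $\mathcal E$ has a **gap at $r$** if $b_r\ge b_{r+1}+2$.

Subbundles are subsheaves with locally free quotient. They correspond bijectively to $K(x)$-subspaces of the generic fibre.

There is no nonzero map $\mathcal O(b)\to\mathcal O(b')$ when $b>b'$. So $\operatorname{top}$ cannot increase on passing to a subsheaf, and an exact sequence $0\to\mathcal F\to\mathcal E\to\mathcal Q\to0$ of bundles gives
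$$\operatorname{top}\mathcal E\le\max(\operatorname{top}\mathcal F,\operatorname{top}\mathcal Q).\tag{2}$$

A **datum** over $K$ is a bundle $\mathcal E$ with subbundles $\mathcal U_1,\dots,\mathcal U_n$. For distinct $\beta_1,\dots,\beta_n$ in an extension $K'$ of $K$, define
$$\mathcal E[\beta]=\ker\Big(\mathcal E_{K'}\longrightarrow\bigoplus_i(\mathcal E/\mathcal U_i)|_{\beta_i}\Big).$$
Its sections are the sections of $\mathcal E$ whose value at $\beta_i$ lies in $\mathcal U_i$ for each $i$. It is a bundle with the same generic fibre as $\mathcal E_{K'}$. Its degree is $\deg\mathcal E-\sum_i\operatorname{rank}(\mathcal E/\mathcal U_i)$, independently of $\beta$.

The space $H^0(\mathcal E[\beta]\otimes\mathcal O(j))$ is the kernel of a matrix whose entries are polynomials in $\beta$. This gives **semicontinuity**: if $\beta$ has entries in a polynomial ring over $K$, and $\beta'$ is a specialization with distinct entries, then
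$$\operatorname{top}\mathcal E[\beta]\le\operatorname{top}\mathcal E[\beta'].\tag{3}$$

A system defines the datum $\mathcal E=\mathcal O^d$, $\mathcal U_i=U_i\otimes\mathcal O$. For this datum,
$$\mathrm{Sol}_k(\beta)=H^0(\mathcal E[\beta]\otimes\mathcal O(k-1)).$$

## 3. Translating a few prefixes

**Lemma 3.** Suppose $\mathcal E[z]$ has a gap at $r$. Then the generic fibre of the sum of its first $r$ summands is defined over $K(x)$. In other words, it does not depend on $z$.

*Proof.* Call this sum $\mathcal G$. Fix $i$, and let $z'$ be $z$ with $z_i$ renamed as a new indeterminate $z_i'$. The same renaming turns $\mathcal G$ into a subbundle $\mathcal G'\subset\mathcal E[z']$. Work over $K(z,z_i')$.

A section of $\mathcal E[z]$ that vanishes at $z_i'$ is a section of $\mathcal E[z']$. We therefore have a map
$$\mathcal G(-z_i')\longrightarrow\mathcal E[z']/\mathcal G'.$$
The summands of the source have degree at least $b_r-1$. Those of the target have degree at most $b_{r+1}\le b_r-2$. So the map is zero. Since $\mathcal G$ and $\mathcal G'$ have equal rank, they have the same generic fibre.

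Write this subspace in reduced row echelon form, using a fixed $K(x)$-basis of the generic fibre of $\mathcal E$. The entries lie in $K(x,z)$ and are unchanged when $z_i$ is renamed, so they do not involve $z_i$. This holds for every $i$. ∎

Let $\mathbf 1_m\in\{0,1\}^n$ be the indicator vector of $\{1,\dots,m\}$, with $\mathbf 1_0=0$. Let $u_1,u_2,\dots$ be indeterminates.

**Proposition 4.** Take any datum of rank $d$ over $K$, and any $a\in K^n$ with distinct entries. There is a set $I\subseteq[n]$ with $|I|\le d-1$ such that
$$\operatorname{top}\mathcal E\Big[a+\sum_{m\in I}u_m\mathbf 1_m\Big]\le\operatorname{top}\mathcal E[z]+d^2 .$$

*Proof.* We use induction on $d$, for all fields at once. Put $\tau=\operatorname{top}\mathcal E[z]$ and
$$\mathcal E_m=\mathcal E[z_1,\dots,z_m,a_{m+1},\dots,a_n]\qquad(0\le m\le n).$$
These bundles all have the same degree, which is at most $d\tau$. So each has $b_d\le\tau$, and any of them without a gap has top at most $\tau+d-1$. If $\mathcal E_0$ has no gap, take $I=\emptyset$. This covers $d=1$.

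*The critical prefix.* Otherwise, let $m$ be the largest index for which $\mathcal E_m$ has a gap, say at $r$. Then
$$\operatorname{top}\mathcal E_m\le\tau+d.\tag{4}$$
This is clear if $m=n$. If $m<n$, it holds because $\mathcal E_m(-z_{m+1})\subseteq\mathcal E_{m+1}$ and $\mathcal E_{m+1}$ has no gap.

*Splitting the datum.* Let $\mathcal E'\subseteq\mathcal E$ be the bundle over $K$ obtained by imposing only the conditions at $a_{m+1},\dots,a_n$. Make it a datum using $\mathcal U_i'=\mathcal U_i\cap\mathcal E'$ for $i\le m$. Call an $m$-tuple $\beta$ *allowed* if its entries are distinct and each is transcendental over $K$. For allowed $\beta$,
$$\mathcal E'[\beta]=\mathcal E[\beta,a_{m+1},\dots,a_n].$$

By Lemma 3 applied to $\mathcal E'$, the generic fibre of the first $r$ summands of $\mathcal E_m$ is defined over $K(x)$. It determines a subbundle $\mathcal F\subset\mathcal E'$ over $K$. Put $\mathcal Q=\mathcal E'/\mathcal F$. Make $\mathcal F$ and $\mathcal Q$ into data by taking $\mathcal U_i^{F}=\mathcal U_i'\cap\mathcal F$ and letting $\mathcal U_i^{Q}$ be the saturation of the image of $\mathcal U_i'$ in $\mathcal Q$.

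The sequence
$$0\to\mathcal F/\mathcal U_i^{F}\to\mathcal E'/\mathcal U_i'\to\mathcal Q/\mathcal U_i^{Q}\to0$$
is exact on generic fibres. It is therefore exact on fibres at any point transcendental over $K$. The maps defining the three kernels below are surjective, so for every allowed $\beta$ the snake lemma gives an exact sequence
$$0\to\mathcal F[\beta]\to\mathcal E'[\beta]\to\mathcal Q[\beta]\to0.\tag{5}$$

For $\beta=(z_1,\dots,z_m)$, the subbundle $\mathcal F[\beta]$ has the same generic fibre as the sum of the first $r$ summands of $\mathcal E_m$, so it equals that sum. Then $\mathcal Q[\beta]$ is isomorphic to the sum of the other summands. By (4), both have top at most $\tau+d$.

*The induction step.* Let $y$ be a new indeterminate. Apply the induction hypothesis to $\mathcal F$ and to $\mathcal Q$ over $K(y)$, with base points $a_1+y,\dots,a_m+y$. This gives sets $I_F,I_Q\subseteq[m]$ of sizes at most $r-1$ and $d-r-1$. Put
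$$\gamma=a+y\mathbf 1_m+\sum_{j\in I_F\cup I_Q}u_j\mathbf 1_j .$$
The first $m$ entries of $\gamma$ form an allowed tuple $\beta$. By (3), setting the unneeded $u_j$ to zero, both $\mathcal F[\beta]$ and $\mathcal Q[\beta]$ have top at most
$$\tau+d+(d-1)^2\le\tau+d^2.$$
By (2) and (5), so does $\mathcal E[\gamma]$.

Take $I=I_F\cup I_Q\cup\{m\}$, omitting $m$ if $m=0$. The coefficients of the vectors $\mathbf 1_j$, $j\in I$, in $\gamma$ are algebraically independent over $K$, and $|I|\le d-1$. ∎

## 4. Removing the remaining defect

Call a system **square** if each $V_i$ has full row rank $r_i\ge0$ and $\sum_i r_i=dk$. Write $\Delta=\det R_k$. If $\Delta(z)\ne0$, then $\mathrm{Sol}_k(z)=0$, and so $\operatorname{top}\mathcal E[z]\le-k$.

For $S\subseteq[n]$, let $a^S$ be the tuple with entries $z_i$ for $i\in S$ and $a_i$ for $i\notin S$.

**Proposition 5.** Take a square system over $K$ of width $d$, with at most $M$ types and with $\Delta(z)\neq0$. Let $a\in K^n$ have distinct entries and satisfy $\operatorname{top}\mathcal E[a]\le-k+d^2$. Then $\Delta(a^S)\ne0$ for some $S$ with $|S|\le Md\,4^d$.

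*Proof.* We may assume that indices of equal type have equal matrices $V_i$. Choose $S$ minimal under inclusion with $\Delta(a^S)\ne0$. Fix a type that occurs in $S$, and let $T\subseteq S$ be the set of indices of that type. It suffices to prove $|T|\le d\,4^d$. We do this by constructing a section of an exterior power of $\mathcal E[a]$ whose degree drops by one for each element of $T$.

Fix $j\in T$. Put $r=r_j$, $W=K^d$ and $N=\binom dr$. Minimality gives $r\ge1$. Let $K'=K(z_i:i\in S\setminus\{j\})$.

**Step 1: a polynomial that vanishes at $a_i$ for all $i\in T$.**
Delete block $j$ from $R_k(a^S)$. The remaining rows are independent, so their kernel has dimension $r$ over $K'$. Choose a basis $f_1,\dots,f_r$ whose entries are polynomials in $x$ and the $z_i$, $i\in S\setminus\{j\}$. Set
$$\varphi=f_1\wedge\dots\wedge f_r\in\Lambda^rW\otimes K'[x].$$
Let $\pi=\Lambda^rV_j$, a linear functional on $\Lambda^rW$. Then
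$$\pi(\varphi)(\xi)=\det\big(V_jf_1(\xi),\dots,V_jf_r(\xi)\big).$$
This vanishes exactly when restoring block $j$ at the point $\xi$ gives a singular matrix. Taking $\xi=z_j$ shows that $\pi(\varphi)\ne0$. Moreover,
$$\pi(\varphi)(a_i)=0\qquad\text{for all }i\in T.\tag{6}$$
For $i=j$, this is minimality of $S$. For $i\ne j$, restore block $j$ at $a_i$, exchange blocks $i$ and $j$, and rename $z_i$ as $z_j$. Since $V_i=V_j$, the result is $R_k(a^{S\setminus\{i\}})$, which is singular by minimality.

**Step 2: a subspace independent of $z$.**
For $J\subseteq S\setminus\{j\}$, expand $\varphi$ as a polynomial in the variables $z_i$, $i\in J$. Let $Z_J$ be the $K'(x)$-span of its coefficients. These spaces increase with $J$, and their dimensions lie between $1$ and $N$.

Start from $J=\emptyset$, and add one index at a time as long as some index increases the dimension. The process stops with $|J|\le N-1$ and $Z_J=Z_{J\cup\{i\}}$ for every $i\in S\setminus\{j\}$. For each such $i$, the space $Z=Z_J$ therefore has a spanning set not involving $z_i$. So its reduced row echelon form involves no $z_i$, and $Z$ is defined over $K(x)$.

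Choose a basis $\varphi_1,\dots,\varphi_\rho$ of $Z$ from among the coefficients of $\varphi$ with respect to $J$. Put
$$Y=\Lambda^\rho(\Lambda^rW),\qquad q=r\rho\le dN,\qquad\Omega=\varphi_1\wedge\dots\wedge\varphi_\rho\in Y\otimes K'[x].$$
Then $\Omega\ne0$ and $\deg\Omega\le q(k-1)$. Here and below, degrees are in $x$.

Since $Z$ is defined over $K(x)$, the line $\Lambda^\rho Z$ has a generator $\omega\in Y\otimes K[x]$ with coprime coordinates. Hence
$$\Omega=h\,\omega\qquad\text{for some nonzero }h\in K'[x].$$

**Step 3: local conditions.**
For each $i\in[n]$, extend a basis of $U_i$ to a basis of $W$. Give weight $0$ to the basis vectors in $U_i$ and weight $1$ to the others. This induces bases of $\Lambda^rW$ and of $Y$, in which the weight of a wedge is the sum of the weights of its factors.

Call a vector polynomial $v$ **$i$-admissible at $\xi$** if each coordinate $v_e$ in the corresponding basis is divisible by $(x-\xi)^{\operatorname{wt}(e)}$. For $v\in W\otimes K'[x]$, this just says $v(\xi)\in U_i$. Wedge products preserve admissibility.

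Near $a_i$, the bundle $\mathcal E[a]$ is freely generated by the vectors $(x-a_i)^{\operatorname{wt}(e)}e$. At all points other than the $a_i$, including infinity, it equals $\mathcal O^d$. So a vector $v\in Y\otimes K'[x]$ that is $i$-admissible at $a_i$ for every $i$ is a global section of
$$\Lambda^\rho\big(\Lambda^r\mathcal E[a]\big)\otimes\mathcal O(\deg v)$$
over $K'$. The bundle $\Lambda^\rho(\Lambda^r\mathcal E[a])$ has top at most $q\cdot\operatorname{top}\mathcal E[a]$. Every nonzero such $v$ therefore satisfies
$$\deg v\ge q(k-d^2).\tag{7}$$

**Step 4: moving the zeros back to $a$.**
For every $i\neq j$, the vector $\varphi$ is $i$-admissible at the $i$-th entry of $a^S$. If also $i\notin J$, this condition passes to the coefficients $\varphi_s$, and hence to $\Omega$. Likewise, (6) passes to each $\varphi_s$.

Let $m_i\le q$ be the largest weight, in the $i$-th basis of $Y$, of a nonzero coordinate of $\omega$. Put $S^\circ=S\setminus(J\cup\{j\})$. A nonzero coordinate of $\omega$ lies in $K[x]$, so it does not vanish at any $z_i$. For $i\in S^\circ$, admissibility of $\Omega$ at $z_i$ thus forces $(x-z_i)^{m_i}\mid h$. Write
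$$h=h_0\prod_{i\in S^\circ}(x-z_i)^{m_i}.$$
The product does not vanish at any entry of $a$. So $h_0\omega$ is $i$-admissible at $a_i$ for every $i\notin S$.

*Claim.* For $i\in T$ we have $m_i\ge1$, and every coordinate of $h_0\omega$ of weight $m_i$ vanishes at $a_i$.

The $i$-th basis of $\Lambda^rW$ has exactly one vector $e^*$ of weight $r$, and all its other vectors have smaller weight. The $e^*$-coordinate is a nonzero scalar multiple of $\pi$. Consider the $N\times\rho$ matrix with columns $\varphi_1,\dots,\varphi_\rho$ in this basis. Its maximal minors are the coordinates of $\Omega$. Its row $e^*$ is nonzero, because $\varphi\in Z$ and $\pi(\varphi)\ne0$. By (6), this row vanishes at $x=a_i$.

If a set of $\rho$ independent rows omits $e^*$, then $e^*$ can be exchanged for one of them, which strictly increases the total weight. So every nonzero maximal minor of the largest weight $m_i$ uses row $e^*$. Hence $m_i\ge r\ge1$, and each such minor vanishes at $a_i$. Dividing by the product over $S^\circ$ proves the claim.

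Now define the nonzero vector polynomial
$$v=h_0\,\omega\prod_{i\in S\setminus T}(x-a_i)^{m_i}\prod_{i\in T}(x-a_i)^{m_i-1}.$$
It is $i$-admissible at $a_i$ for every $i$. For $i\notin S$ this was shown above. For $i\in S\setminus T$ it follows from the definition of $m_i$. For $i\in T$ it follows from the claim. Also,
$$\deg v=\deg\Omega+\sum_{i\in J\cup\{j\}}m_i-|T|\ \le\ q(k-1)+Nq-|T|.$$
Comparing with (7) gives
$$|T|\le q(N+d^2)\le dN(N+d^2)\le d\,4^d,$$
where the last step uses $N\le2^{d-1}$ and $d^2\le3\cdot2^{d-1}$. ∎

## 5. The Sidon substitution

We need a Sidon property in which only one of the two sums has small support. The proof is the classical argument that the moment curve is neighborly.

**Lemma 6.** Let $\mu,\nu\in\mathbb Z_{\ge0}^n$ each have coordinate sum at most $D$, and let $0\le c,c'\le nD$ be integers. Suppose $\mu$ has at most $t$ nonzero coordinates and
$$c+\sum_m\mu_me_m=c'+\sum_m\nu_me_m.$$
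Then $c=c'$ and $\mu=\nu$.

*Proof.* The base-$B$ digits of the left side are $c$ and the numbers $\sum_m\mu_mm^s$ for $0\le s\le2t$, since all of these are less than $B$. The same holds on the right. So $c=c'$, and $\sum_m\mu_mg(m)=\sum_m\nu_mg(m)$ for every real polynomial $g$ of degree at most $2t$.

Taking $g(X)=\prod_{m\in\operatorname{supp}\mu}(X-m)^2$ shows that $\operatorname{supp}\nu\subseteq\operatorname{supp}\mu$. Taking Lagrange interpolation polynomials on $\operatorname{supp}\mu$ then gives $\mu=\nu$. ∎

**Proof of Theorem 2.** We may assume that each type is represented by one fixed matrix of full row rank. Let $\sigma=\operatorname{rank}R_k(z)$. Specialization cannot increase rank, so it suffices to show that $\operatorname{rank}R_k(\alpha)\ge\sigma$.

*Making the system square.* Keep $\sigma$ independent rows of $R_k(z)$. This keeps a subset of the rows of each $V_i$, so it leaves at most $M2^d$ types.

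While a nonzero solution $f$ remains, choose a coordinate $s$ with $f_s\ne0$ and append the condition $f_s(z')=0$ at a new indeterminate $z'$. Each such step increases the rank by one. We end with a square system on $n'\ge n$ points, with at most $M2^d+d$ types and with nonzero determinant $\Delta$.

*Finding a monomial of small support.* Let $w$ be an indeterminate, and put $a=(w,w^2,\dots,w^{n'})$. Proposition 4, over $\mathbb F(w)$, gives a set $I$ with $|I|\le d-1$ such that $a'=a+\sum_{m\in I}u_m\mathbf 1_m$ satisfies
$$\operatorname{top}\mathcal E[a']\le-k+d^2.$$
Proposition 5, over $\mathbb F(w,(u_m)_{m\in I})$, then gives a set $S$ with $|S|\le(M2^d+d)\,d\,4^d$ and $\Delta((a')^S)\ne0$.

The $i$-th unit vector equals $\mathbf 1_i-\mathbf 1_{i-1}$. Hence $\Delta\big(a+\sum_{m\in I'}u_m\mathbf 1_m\big)\ne0$ for a set $I'\subseteq[n']$ with
$$|I'|\le d+2|S|\le4Md\,8^d\le t.$$
At this tuple, the $\sigma$ rows we kept are independent. They involve only the first $n$ points, and on those coordinates $\mathbf 1_m=\mathbf 1_n$ for all $m>n$.

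So there is a $\sigma\times\sigma$ minor $\Delta_0$ of the original matrix $R_k$ such that
$$\Gamma(w,u_1,\dots,u_n)=\Delta_0\Big(\big(w^i+\textstyle\sum_{m=i}^nu_m\big)_{i\in[n]}\Big)$$
stays nonzero when all but at most $t$ suitably chosen $u_m$ are set to zero. Thus $\Gamma$ has a monomial $w^cu^\mu$ with $|\operatorname{supp}\mu|\le t$.

*Substituting.* We have $\deg\Delta_0\le dk(k-1)\le D$. So $\Gamma$ has degree at most $D$ in $u$ and at most $nD$ in $w$. Substitute $w=y$ and $u_m=y^{e_m}$. By Lemma 6, no other monomial of $\Gamma$ is sent to the same power of $y$ as $w^cu^\mu$.

The result is therefore a nonzero polynomial in $\mathbb F[y]$, of degree at most $De_n$. Its value at $\theta$ is $\Delta_0(\alpha)$, which is nonzero by the choice of $\theta$. ∎

## 6. Consequences for codes

**Proof of Theorem 1.** Take $\mathbb F=\mathbb F_p$ and $t=\ell\,16^\ell$. Shoup's algorithm [Sho] deterministically finds an irreducible polynomial over $\mathbb F_p$ of any given degree, in time polynomial in $p$ and that degree. Use it to find an irreducible $g$ of degree $De_n+1=n^{2^{O(\ell)}}$. Let $\theta$ be the class of $y$ in $\mathbb F_p[y]/(g)$, and output the points (1). This takes the stated time.

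Let $G$ be the $k\times n$ Vandermonde matrix of $\alpha$, and let $A_1,\dots,A_\ell$ have size at most $k$. The annihilator of $G_{A_j}$ is
$$C_j=\{f:\deg f<k,\ f(\alpha_i)=0\text{ for all }i\in A_j\},$$
which has dimension $k-|A_j|$. Therefore
$$\dim\bigcap_jG_{A_j}=k-\sum_j(k-|A_j|)+\dim\Big\{(f_j)\in\bigoplus_jC_j:\ \sum_jf_j=0\Big\}.$$

After eliminating $f_\ell$, the last space is $\mathrm{Sol}_k(\alpha)$ for a system over $\mathbb F_p$ of width $d=\ell-1$. The type of $i$ depends only on the set $\{j:i\in A_j\}$, so there are at most $M=2^\ell$ types. Since $4Md\,8^d\le t$, Theorem 2 shows that the intersection has the same dimension as for $\mathrm{RS}_k(z)$. Part 1 now follows from (F1).

The dual of $\mathrm{RS}_k(\alpha)$ is $\mathrm{RS}_{n-k}(\alpha)$ with its columns rescaled by nonzero scalars. Rescaling does not change column spans, so the dual is MDS($\ell$) by part 1. Part 2 follows from (F2), and part 3 follows from (F3). ∎

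Theorem 2 also transfers arbitrary agreement patterns among boundedly many codewords. In particular, every list-recovery guarantee of the generic code with list size below $\ell$ holds for the following explicit code.

**Corollary 7.** Let $t\ge4\ell^{\ell+1}8^\ell$, let $\alpha$ be given by (1), and let $k\le n$. For any distinct $c_1,\dots,c_\ell\in\mathrm{RS}_k(\alpha)$, there are distinct $c_1',\dots,c_\ell'\in\mathrm{RS}_k(z)$ such that $c_j'$ and $c_{j'}'$ agree in every position where $c_j$ and $c_{j'}$ agree.

*Proof.* The agreements form a system of width $\ell$ whose types correspond to partitions of $[\ell]$. There are at most $\ell^\ell$ of these.

For a pair $j\ne j'$, add the equation $f_j=f_{j'}$ at all $n$ points. This gives another system of the same kind. Its solutions are the original solutions with $f_j=f_{j'}$ as polynomials. At $\alpha$ they form a proper subspace, so by Theorem 2 they also form a proper subspace at $z$. A vector space over the infinite field $\mathbb F(z)$ is not a finite union of proper subspaces. Hence some solution at $z$ has pairwise distinct components. ∎

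## References

* **[AGG]** O. Alrabiah, R. Goyal, V. Guruswami. ECCC preprint, 2026; companion paper to arXiv:2611.07607. Parameters as reported in [CGG+].
* **[ASS]** M. Agrawal, C. Saha, N. Saxena. Quasi-polynomial hitting-set for set-depth-Δ formulas. STOC 2013.
* **[BCP+]** J. Brakensiek, Y. Chen, A. Putterman, Z. Zhang, K. Z. Zheng. Algorithmic list decoding of Reed–Solomon codes up to capacity. arXiv:2609.08005.
* **[BDG]** J. Brakensiek, M. Dhar, S. Gopi. Improved field size bounds for higher order MDS codes. arXiv:2212.11262.
* **[BGM22]** J. Brakensiek, S. Gopi, V. Makam. Lower bounds for maximally recoverable tensor codes and higher order MDS codes. IEEE Trans. Inf. Theory, 2022.
* **[BGM23]** J. Brakensiek, S. Gopi, V. Makam. Generic Reed–Solomon codes achieve list-decoding capacity. STOC 2023; arXiv:2206.05256.
* **[CGG+]** A. Chatterjee, S. Ghosh, Z. Guo, R. Gurjar, R. Raj, Z. Zhang. Deterministic constructions of Reed–Solomon codes beyond the Johnson bound. arXiv:2610.31922.
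* **[FNS]** E. Feneux, A. Neri, P. Santonastaso. Explicit higher order MDS codes of dimension three in every characteristic. arXiv:2612.07795.
* **[HM]** M. Hazewinkel, C. Martin. A short elementary proof of Grothendieck's theorem on algebraic vectorbundles over the projective line. J. Pure Appl. Algebra, 1982.
* **[KV]** M. Kumar, B. L. Volk. Lower bounds for matrix factorization. arXiv, April 2019.
* **[Lov]** S. Lovett. MDS matrices over small fields: a proof of the GM-MDS conjecture. FOCS 2018.
* **[Roth]** R. M. Roth. Higher-order MDS codes. IEEE Trans. Inf. Theory, 2022.
* **[Sho]** V. Shoup. New algorithms for finding irreducible polynomials over finite fields. Math. Comp., 1990.
* **[ST]** C. Shangguan, I. Tamo. Combinatorial list-decoding of Reed–Solomon codes beyond the Johnson radius. STOC 2020.
* **[YH]** H. Yildiz, B. Hassibi. Optimum linear codes with support-constrained generator matrices over small fields. IEEE Trans. Inf. Theory, 2019.
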